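\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[round,authoryear]{natbib}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{external}{External result}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\indc}{\mathbf 1}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\dc}{d_{\mathrm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rI}{\mathrm{I}}
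\newcommand{\rII}{\mathrm{II}}

\begin{document}
\title{Dimension-Free Berry--Esseen Bounds for Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies normal approximation over all convex sets for a standardized sum of independent random vectors in $\R^d$. Bentkus bounded the error by a constant times $d^{1/4}\sum_i\E|X_i|^3$ and asked whether the factor $d^{1/4}$ can be removed. We prove that it can. The result is one case of a family of dimension-free bounds, indexed by a moment order $3\le p<6$. For $n$ identically distributed observations of length of order $\sqrt d$, the case $p=4$ gives the rate $d/\sqrt n$. This relaxes the growth condition $d=o(n^{2/5})$ to $d=o(n^{1/2})$. When the third moments vanish, the rate improves to $d^{3/4+\epsilon}/\sqrt n$. Two examples show that neither exponent of $d$ can be lowered. The proof reads a change of Gaussian covariance both as a quadratic tilt and as a coupling. This allows a small block of summands to be replaced by smooth ones, and a recursion over scales then transfers their smoothness to the whole sum.
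\end{abstract}

\section{Introduction}\label{sec:intro}
Many multivariate tests accept the null hypothesis when a normalized sum falls in a convex set. Sum-type tests use ellipsoids, max-type tests use rectangles, and a simultaneous test uses their intersection. A normal approximation that is uniform over convex sets controls the size and power of all these procedures together. Its usefulness in high dimensions depends on how the error grows with the number of coordinates.

Let $X_1,\ldots,X_n$ be independent centered vectors in $\R^d$ whose sum $S$ has identity covariance, and let $Z$ be standard normal. Write
\[
\Delta(S)=\sup_{A\text{ convex}}|\Prob(S\in A)-\Prob(Z\in A)|,
\qquad L_p=\sum_{i=1}^n\E|X_i|^p .
\]
Following work of \citet{nagaev}, \citet{gotze} and others, \citet{bentkus03} proved for identically distributed summands that
\begin{equation}\label{eq:bentkus}
\Delta(S)\le Cd^{1/4}L_3 .
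\end{equation}
He left open whether $d^{1/4}$ can be replaced by a smaller factor, and in particular by one. An example of \citet{nagaev} shows that the factor cannot tend to zero. \citet{bentkus05} extended \eqref{eq:bentkus} to nonidentical summands, and \citet{raic} obtained the explicit coefficient $42d^{1/4}+16$. The factor is the order of the largest Gaussian perimeter of a convex set \citep{ball,nazarov}, so a better perimeter estimate cannot remove it.

Higher moments give better growth conditions. Suppose that each $|X_i|$ is of order $\sqrt{d/n}$. Then \eqref{eq:bentkus} has order $d^{7/4}/\sqrt n$. The transportation bounds of \citet{zhai}, \citet{emz} and \citet{bonis} lead, up to logarithms, to the condition $d=o(n^{2/5})$. \citet{fk} prove
\begin{equation}\label{eq:fk}
\Delta(S)\le Cd^{1/4}L_4^{1/2}\max\{1,|\log L_4|\},
\end{equation}
which has order $d^{5/4}/\sqrt n$ up to a logarithm. To our knowledge, \eqref{eq:bentkus} and \eqref{eq:fk} are the best general bounds available. The ratio $d^2/n$ was identified as critical by \citet{portnoy}, whose positive results need smoothness conditions. Rectangles admit much larger dimensions \citep{cck,cckk}, but those results do not cover general convex sets.

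One step of our proof resembles an argument of \citet{lyw}. To prove that their Sum and Max statistics are asymptotically independent, they tilt a Gaussian law by a quadratic form. The tilted law is again Gaussian, so it can be coupled with the original one, and the maximum can be followed along the coupling. We use the same two descriptions of a covariance change. A convex set is a sublevel set of a maximum of affine functions. The coupling shows how this maximum moves, and the tilt bounds the change in its law by a Frobenius norm. This recovers the anisotropic perimeter bound of \citet{nazarov}. It also lets us change the distribution, and even the variance, of a block of summands at a cost governed by the Frobenius norm of the block's covariance. The main work is to show that a very small block is enough.

We obtain three results. First, $\Delta(S)\le CL_3$ with an absolute constant, which answers the question of Bentkus. Second, $\Delta(S)\le CL_4^{1/2}$, which removes both the dimension factor and the logarithm from \eqref{eq:fk} and gives the sharp condition $d=o(n^{1/2})$. Third, skewness is the only obstruction at that threshold: without it, $d$ may grow like any power of $n$ below $n^{2/3}$, and this exponent is also sharp. No density or independence of coordinates is assumed.

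Section~\ref{sec:model} fixes the setting. Section~\ref{sec:method} outlines the method, and Section~\ref{sec:theory} states the results. Appendix~\ref{app:prelim} contains the tools used in the proofs of Appendices~\ref{app:signs}--\ref{app:lower}.

\section{Model and approximation target}\label{sec:model}
For random vectors $Y,Y'$ in $\R^d$, let $\dtv(Y,Y')$ be the supremum of $|\Prob(Y\in A)-\Prob(Y'\in A)|$ over Borel sets, and let $\dc(Y,Y')$ be the supremum over convex Borel sets. Thus $\Delta(Y)=\dc(Y,Z)$. Both distances are invariant under a common invertible affine map, and neither increases when an independent vector is added to both arguments. Compact convex sets suffice in the definition of $\dc$, by inner regularity and because the convex hull of a compact set is compact.

\begin{assumption}[Summands]\label{ass:X}
The vectors $X_1,\ldots,X_n$ are independent and centered, and $S=\sum_iX_i$ has covariance $I_d$.
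\end{assumption}
By affine invariance, any nonsingular covariance reduces to this case. Our target is a bound for $\Delta(S)$ in which $d$ enters only through moments of the summands.

\medskip
\noindent\textbf{Notation.} We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_F$ and $\langle\cdot,\cdot\rangle$ for the Frobenius norm and inner product of tensors. The $k$th cumulant tensor of $Y$ is $\kappa_k(Y)$, so that $\kappa_3(S)=\sum_i\E X_i^{\otimes3}$. The variables $\eps_i$ are independent uniform signs, and the $g_i$ are independent standard normal variables. Positive constants $c,C$ may vary from line to line and never depend on $n$, $d$ or the distributions.

\section{Method}\label{sec:method}
The approximation is built in three steps. For this outline, suppose that all summands have length about $r$, so that $L_3\approx rd$ and $L_4^{1/2}\approx r\sqrt d$.

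\paragraph{Step 1: extraction of signs.}
Let $X_i'$ be an independent copy of $X_i$. Then $X_i$ has the law of $(X_i+X_i')/2+\eps_i(X_i-X_i')/2$. Conditioning on the pairs leaves a sum $\sum_i\eps_iv_i$ with fixed vectors $v_i$. Once this sum is replaced by a Gaussian vector, the remaining comparison is smooth, and its leading term is $\|\kappa_3(S)\|_F$. The extraction of two-point components is a classical device \citep{kolmogorov}.

\paragraph{Step 2: replacement of a small block.}
Choose a block $B$ whose covariance $V_B$ is about $s^2I_d$. In the convex order, a sign lies between two multiples of a bounded variable with a smooth density. We make both substitutions on $B$. By the tilting argument, the cost is of order $\|V_B\|_F^{1/2}\approx sd^{1/4}$.

\paragraph{Step 3: propagation of smoothness.}
The modified block is smooth at scale $s$. A small translation of a sum of signs is approximately a linear tilt of the signs, with an error given by higher cumulants. Independent pieces that are already smooth control this error. The combined sum is therefore smooth at a larger scale, and we repeat the argument along a tree. A composition argument in the tradition of \citet{bergstrom} completes the comparison.

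\begin{remark}
The bounds \eqref{eq:bentkus} and \eqref{eq:fk} correspond to smoothing at the scales $rd$ and $r\sqrt d$. Step~3 can start from $s=rd^{\epsilon}$. The perimeter factor $d^{1/4}$ is still paid, but it multiplies a much smaller length. When the summands have different lengths, each length class receives its own smoothing scale.
\end{remark}

\section{Theoretical results}\label{sec:theory}
\subsection{Dimension-free bounds}
We begin with the sums produced by Step~1.

\begin{proposition}[Sums of signs]\label{prop:signs}
Let $3\le p<6$. Suppose that $v_1,\ldots,v_n\in\R^d$ and $\delta>0$ satisfy
\begin{equation}\label{eq:class}
\sum_iv_iv_i\T=I_d,\qquad \max_i|v_i|\le\delta,\qquad \sum_i|v_i|^p\le\delta^{p-2}.
\end{equation}
Then $\Delta(\sum_i\eps_iv_i)\le C_p\delta$, where $C_p$ depends only on $p$.
\end{proposition}
General summands contribute one further term.

\begin{theorem}[Normal approximation over convex sets]\label{thm:main}
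Under Assumption~\ref{ass:X}, for every $3\le p<6$ with $L_p<\infty$,
\[
\Delta(S)\le C_p\Bigl\{\Bigl\|\sum_i\E X_i^{\otimes3}\Bigr\|_F+L_p^{1/(p-2)}\Bigr\},
\]
where $C_p$ depends only on $p$.
\end{theorem}
For $p=3$ and $p=4$, the first term is at most the second.

\begin{corollary}[Third- and fourth-moment bounds]\label{cor:lyap}
Under Assumption~\ref{ass:X}, with an absolute constant $C$,
\[
\Delta(S)\le C\min\Bigl\{\sum_i\E|X_i|^3,\ \Bigl(\sum_i\E|X_i|^4\Bigr)^{1/2}\Bigr\}.
\]
\end{corollary}

\begin{corollary}[Identically distributed observations]\label{cor:iid}
Let $\xi_1,\ldots,\xi_n$ be i.i.d.\ and centered with covariance $I_d$, and let $S=n^{-1/2}\sum_i\xi_i$.
\begin{enumerate}
\item[(i)] If $\E|\xi_1|^4\le\gamma^4d^2$, then $\Delta(S)\le C\gamma^2d/\sqrt n$.
\item[(ii)] If $\E|\xi_1|^6\le\gamma^6d^3$ and $\E\xi_1^{\otimes3}=0$, then $\Delta(S)\le C_\epsilon\gamma^2d^{3/4+\epsilon}/\sqrt n$ for every $\epsilon>0$.
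\end{enumerate}
\end{corollary}
For any matrix $H$ and vector $\mu$, the set $\{x:|Hx+\mu|\le s,\ \|Hx+\mu\|_\infty\le t\}$ is convex. The corollary therefore applies to the joint law of Sum and Max statistics, under the null and under arbitrary shifts, whether or not they are asymptotically independent.

\subsection{Sharpness of the growth conditions}
The next result gives matching examples with bounded observations.

\begin{proposition}[Lower bounds]\label{prop:lower}
In Corollary~\ref{cor:iid}, let $n\ge d$ and $\xi_1=\sqrt d\,\eta\,e_J$, where $e_J$ is a uniformly chosen coordinate vector, independent of $\eta$.
\begin{enumerate}
\item[(i)] If $\Prob(\eta=2)=1/5$ and $\Prob(\eta=-1/2)=4/5$, then $\Delta(S)\ge1-Cn/d^2$.
\item[(ii)] If $\eta$ is a uniform sign, then $\Delta(S)\ge1-Cn^2/d^3$.
\end{enumerate}
\end{proposition}
Part (i) is a bounded example at the threshold of \citet{portnoy}. It shows that the tensor term in Theorem~\ref{thm:main} cannot be dropped for any $p>4$. Part (ii) uses a lattice obstruction, as \citet{zhai} does for transportation distance. It shows that the theorem fails for every $p>6$.

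\section{Conclusion}\label{sec:conclusion}
The Berry--Esseen inequality holds over convex sets with a constant independent of the dimension. For observations of length of order $\sqrt d$, two separate obstructions limit the approximation. Skewness can remain visible until $n$ is of order $d^2$, and discreteness until $n$ is of order $d^{3/2}$.

Our constants are large and have not been optimized. They diverge as $p$ approaches six, and the proof does not decide that endpoint.

\appendix
\section{Preliminary results}\label{app:prelim}
We treat in turn the tilting argument, smoothness, cumulant expansions and random sampling.

\subsection{Quadratic tilts and block replacement}
\begin{lemma}[Size of a quadratic tilt]\label{lem:tilt}
If $V\succeq I_d/2$, then $\dtv\{N(\mu,V),Z\}\le(|\mu|+\|V-I_d\|_F)/2$.
\end{lemma}
\begin{proof}
Let $x_j\ge-1/2$ be the eigenvalues of $V-I_d$. The relative entropy is $\frac12[|\mu|^2+\sum_j\{x_j-\log(1+x_j)\}]\le\frac12(|\mu|^2+\sum_jx_j^2)$. Apply Pinsker's inequality.
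\end{proof}

Up to its constant, the next bound is due to \citet{nazarov}. We prove it by comparing a tilt with a coupling.

\begin{lemma}[Boundary layers]\label{lem:layer}
Let $A$ be a nonempty compact convex set with support function $h_A$, let $\Sigma\succ0$, and put
\[
D(x)=\max_{\theta\T\Sigma\theta=1}\{\theta\T x-h_A(\theta)\}.
\]
Then $A=\{D\le0\}$, and $\Prob\{t\le D(Z)\le t+s\}\le s(2\|\Sigma\|_F)^{1/2}$ for $t\in\R$ and $s\ge0$.
\end{lemma}
\begin{proof}
The first statement is the separation theorem. The convex function $D$ is differentiable almost everywhere, and there $\nabla D$ is the maximizing $\theta$. For an independent copy $Z'$ of $Z$, the variable $g=\nabla D(Z)\T\Sigma^{1/2}Z'$ is therefore standard normal and independent of $Z$. For $t>0$, convexity gives
\[
D(Z+\sqrt t\,\Sigma^{1/2}Z')\ge D(Z)+\sqrt t\,g .
\]
The argument on the left has law $N(0,I_d+t\Sigma)$. By Lemma~\ref{lem:tilt}, every nondecreasing $\phi:\R\to[0,1]$ satisfies
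\[
\E\phi\{D(Z)+\sqrt t\,g\}-\E\phi\{D(Z)\}\le t\|\Sigma\|_F/2 .
\]
Let $\phi$ be the distribution function of $N(y,\eta^2)$, divide by $t/2$ and let $t\downarrow0$. This gives $\E\phi''\{D(Z)\}\le\|\Sigma\|_F$. The left side equals $-f_\eta'(y)$, where $f_\eta$ is the density of $D(Z)+\eta g$. Hence $f_\eta(y+z)\ge f_\eta(y)-z\|\Sigma\|_F$ for $z\ge0$, and integration yields $f_\eta(y)^2\le2\|\Sigma\|_F$. Let $\eta\downarrow0$.
\end{proof}

\begin{external}[Convex Poincar\'e inequality]\label{ext:poincare}
If $z$ has independent coordinates in $[-\lambda,\lambda]$ and $f$ is convex and $1$-Lipschitz, then $\operatorname{Var}f(z)\le4\lambda^2$. This is the Lipschitz case of \citet[Theorem 3.17]{blm}, rescaled.
\end{external}

\begin{lemma}[Replacement of a block]\label{lem:block}
Let $v_i$, $i\in B$, be finitely many vectors and put $V_B=\sum_{i\in B}v_iv_i\T$. Let $u_i$ be i.i.d.\ and symmetric, with $|u_i|\le1$ and $\E|u_i|=a>0$. For $R$ independent of the $u_i$ and $\eps_i$, set
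\[
S^0=R+\sum_{i\in B}\eps_iv_i,\qquad S^-=R+\sum_{i\in B}u_iv_i,\qquad S^+=R+a^{-1}\sum_{i\in B}u_iv_i .
\]
Then $\Delta(S^0)\le3\max\{\Delta(S^-),\Delta(S^+)\}+Ca^{-1}\|V_B\|_F^{1/2}$.
\end{lemma}
\begin{proof}
Fix $A$ and $\Sigma\succ V_B$, define $D$ as in Lemma~\ref{lem:layer}, and put $\gamma=(2\|\Sigma\|_F)^{1/2}$ and $\ell=3/a$. For $*\in\{-,0,+\}$, write $D_*=D(S^*)$ and $m_*=\E(D_*\mid R)$. A centered variable in $[-1,1]$ is a conditional expectation of a uniform sign. Also, writing $u_i=\eps_i|u_i|$ with independent factors gives $\eps_i=\E(u_i/a\mid\eps_i)$. Jensen's inequality therefore shows that
\[
m_-\le m_0\le m_+ .
\]
The map $z\mapsto D(x+\sum_iz_iv_i)$ is convex and $1$-Lipschitz, because $\theta\T V_B\theta\le1$ in the definition of $D$. External result~\ref{ext:poincare} gives $\Prob(|D_*-m_*|>j\ell\mid R)\le1/(2j^2)$ for $j\ge1$.

The event that $D$ lies in an interval is a difference of two convex sets. Taking $j=1$ and using Lemma~\ref{lem:layer}, we find for each interval $J$ of length $\ell$ that
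\[
\Prob(m_*\in J)\le2\Prob(D_*\in J+[-\ell,\ell])\le Q_*:=6\ell\gamma+4\Delta(S^*).
\]
Divide the range of $m_*$ into such intervals. Since $\sum_{j\ge8}1/(2j^2)\le1/8$, for every $t$,
\[
\Prob(m_*\le t,\ D_*>t+8\ell)\le Q_*/8,\qquad
\Prob(D_*\le t,\ m_*>t+8\ell)\le Q_*/8 .
\]
Together with the ordering of the conditional means, these bounds give
\[
\Prob(D_+\le-16\ell)-\frac{Q_0+Q_+}8\le\Prob(S^0\in A)\le\Prob(D_-\le16\ell)+\frac{Q_0+Q_-}8 .
\]
The two outer probabilities differ from $\Prob(Z\in A)$ by at most $16\ell\gamma+\Delta(S^\pm)$. Taking the supremum over $A$ yields
\[
\Delta(S^0)\le18\ell\gamma+\tfrac32\max\{\Delta(S^-),\Delta(S^+)\}+\tfrac12\Delta(S^0).
\]
Rearrange and let $\Sigma$ decrease to $V_B$.
\end{proof}

\subsection{Smoothness}
Let $\mathcal C$ be the class of smooth $\psi:\R^d\to[-1,1]$ with bounded derivatives of every order. Then $2\dtv(Y,Y')=\sup_{\psi\in\mathcal C}|\E\psi(Y)-\E\psi(Y')|$. With $\partial_e=e\T\nabla$, put
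\[
\rho(Y)=\sup\{|\E\partial_e\psi(Y)|:\psi\in\mathcal C,\ |e|=1\}.
\]
Call $Y$ \emph{$(q,\rho)$-smooth} if $\|\E\nabla^k\psi(x+Y)\|_F\le\rho^k$ for all $\psi\in\mathcal C$, $x\in\R^d$ and $1\le k\le q$. Directional bounds give Frobenius bounds with no loss in the dimension, by a Gaussian averaging argument of the kind used by \citet{mz}.

\begin{lemma}[Higher derivatives]\label{lem:smooth}
If $Y_1,\ldots,Y_q,R$ are independent and $\rho(Y_k)\le\rho$ for all $k$, then $Y_1+\cdots+Y_q+R$ is $(q,2\rho)$-smooth. A vector with an independent Gaussian summand of covariance at least $sI_d$ is $(q,2\sqrt{q/s})$-smooth.
\end{lemma}
\begin{proof}
Let $\Psi:\R^d\to\R^m$ be smooth with bounded derivatives and $|\Psi|\le1$. For a standard normal $G$ in $\R^m$, put $\psi_G=\exp(|\Psi|^2/2)\sin(G\T\Psi)$. Then $\psi_G/2\in\mathcal C$ and $\Psi=\E_G(G\psi_G)$. For any $m\times d$ matrix $H$,
\[
\langle H,\E\nabla\Psi(x+Y_k)\rangle=\E_G\E\,\partial_{H\T G}\psi_G(x+Y_k)\le2\rho\,\E|H\T G|\le2\rho\|H\|_F .
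\]
Thus $\|\E\nabla\Psi(x+Y_k)\|_F\le2\rho$. Define $\Psi_0=\psi$ and $\Psi_k(x)=\E\nabla\Psi_{k-1}(x+Y_k)$. Induction gives $\|\Psi_k\|_F\le(2\rho)^k$, and averaging over the remaining summands preserves this bound. For the last statement, integration by parts gives $\rho(\sqrt{s/q}\,Z)\le\sqrt{q/s}$.
\end{proof}

\subsection{Cumulant expansions}
In this subsection, $S=\sum_iX_i$ has independent centered summands with all moments finite, and an arbitrary covariance $V$. For random tensors $P_i$,
\begin{equation}\label{eq:bessel}
\Bigl\|\sum_i\E(X_i\otimes P_i)\Bigr\|_F^2\le\|V\|\sum_i\E\|P_i\|_F^2 .
\end{equation}
For scalar $P_i$, this is the Cauchy--Schwarz inequality applied to $\sum_i\E(e\T X_i)P_i$ with $|e|=1$. The general case follows by summing over entries. The expansion below is the multivariate form of one in \citet{barbour}.

\begin{lemma}[Cumulants]\label{lem:cumulant}
For $k\ge2$, $\|\kappa_k(S)\|_F\le C_k\min\{L_k,(\|V\|L_{2k-2})^{1/2}\}$. If $q\ge3$ and $F:\R^d\to\R^d$ is smooth with bounded derivatives, then
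\[
\Bigl|\E\,S\T F(S)-\sum_{k=2}^{q-1}\frac{\langle\kappa_k(S),\E\nabla^{k-1}F(S)\rangle}{(k-1)!}\Bigr|
\le C_qL_q\sup_x\|\nabla^{q-1}F(x)\|_F .
\]
\end{lemma}
\begin{proof}
A cumulant is a linear combination of products of moment tensors. Isolating the factor that carries the first index gives $\kappa_k(X_i)=\E(X_i\otimes P_i)$, with $\|P_i\|_F\le C_k(|X_i|^{k-1}+\E|X_i|^{k-1})$. Cumulants add, so the triangle inequality and \eqref{eq:bessel} prove the first statement.

For the second, conditioning on the other summands reduces the claim to a single summand $X$. The expression on the left vanishes for polynomial $F$ of degree at most $q-2$, as one sees by comparing coefficients in $\nabla\varphi=\varphi\nabla\log\varphi$, where $\varphi$ is the characteristic function of $X$. Subtract from $F$ its Taylor polynomial of that degree at zero. For $1\le k<q$, the derivative of order $k-1$ of the remainder has norm at most $|x|^{q-k}\sup\|\nabla^{q-1}F\|_F$. Now use $\E|X|^k\,\E|X|^{q-k}\le\E|X|^q$.
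\end{proof}

\begin{lemma}[Comparison in the presence of a smooth summand]\label{lem:compare}
Let $S$, $W$ and $Z_V\sim N(0,V)$ be independent. If $W+\sqrt t\,Z_V$ is $(q,\rho_t)$-smooth for $0<t<1$, then
\[
\dtv(S+W,Z_V+W)\le C_q\int_0^1\Bigl\{\sum_{k=3}^{q-1}\|\kappa_k(S)\|_F\,\rho_t^k+L_q\rho_t^q\Bigr\}dt .
\]
\end{lemma}
\begin{proof}
For $\psi\in\mathcal C$, put $f_t(x)=\E\psi(x+W+\sqrt t\,Z_V)$ and $F_t(x)=(1-t)^{-1/2}(\nabla f_t)(\sqrt{1-t}\,x)$. Gaussian integration by parts gives
\[
\frac d{dt}\E f_t(\sqrt{1-t}\,S)=\tfrac12\bigl\{\langle V,\E\nabla F_t(S)\rangle-\E\,S\T F_t(S)\bigr\}.
\]
We have $\|\nabla^{k-1}F_t\|_F\le\rho_t^k$ for $2\le k\le q$. Apply Lemma~\ref{lem:cumulant} and integrate.
\end{proof}

\subsection{Random sampling}
\begin{external}[Matrix Bernstein inequality with intrinsic dimension]\label{ext:bern}
Let $H_i$ be independent centered symmetric matrices with $\|H_i\|\le L$. Let $W\succeq\sum_i\E H_i^2$ and $v=\|W\|$. For $t\ge\sqrt v+L/3$, \citet[Theorem 7.7.1]{tropp}, following \citet{minsker}, gives
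\[
\Prob\Bigl\{\lambda_{\max}\Bigl(\sum_iH_i\Bigr)\ge t\Bigr\}\le\frac{4\tr W}{v}\exp\Bigl(-\frac{t^2/2}{v+Lt/3}\Bigr).
\]
\end{external}

\begin{lemma}[Sample covariance]\label{lem:sample}
Let $y_i$ be independent vectors with $|y_i|\le r$ and $V=\sum_i\E y_iy_i\T\preceq I_d$. For $0<\eta\le1$,
\[
\Prob\Bigl(\Bigl\|\sum_iy_iy_i\T-V\Bigr\|\ge\eta\Bigr)\le8(1+\tr V)\exp\{-\eta^2/(3r^2)\}.
\]
\end{lemma}
\begin{proof}
If $\eta<r+r^2/3$, the right side exceeds one. Otherwise, apply External result~\ref{ext:bern} to $H_i=\pm\diag(y_iy_i\T-\E y_iy_i\T,0)$, with $W=r^2\diag(V,1)$ and $v=L=r^2$.
\end{proof}

\section{Proof of the bound for sums of signs}\label{app:signs}
\begin{proof}[Proof of Proposition~\ref{prop:signs}]
Let $\Delta^*(\delta)$ be the supremum of $\Delta(\sum_i\eps_iv_i)$ over all $n$, $d$ and systems satisfying \eqref{eq:class}. Set
\[
b=p-2,\qquad \beta=\frac{b+4}8,\qquad q=2+\Bigl\lceil\frac8{1-\beta}\Bigr\rceil,\qquad M=(2q)^{2/(1-\beta)} .
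\]
Then $b/4<\beta<1$, $q>6$, $M^{2\beta}\ge2q$ and $(2q)^{q-2}\ge M^b$. A large number $K\ge1$, depending only on $p$, will be fixed at the end. In this proof, $c$ and $C$ depend on $p$ but not on $K$. Until the last step, assume $K\delta\le c$ for a sufficiently small $c$.

Fix a system satisfying \eqref{eq:class} and discard its zero vectors. For $l\ge0$, define
\[
r_l=\delta M^{-l},\qquad s_l=K\delta M^{-\beta l},\qquad
J_l=\{i:r_{l+1}<|v_i|\le r_l\},\qquad \Sigma_l=\sum_{i\in J_l}v_iv_i\T .
\]
These satisfy
\begin{equation}\label{eq:scales}
\sum_l\Sigma_l=I_d,\qquad \tr\Sigma_l\le\delta^b/r_{l+1}^b=M^{b(l+1)},\qquad r_l/s_l=K^{-1}(2q)^{-2l}.
\end{equation}
A \emph{word} is an element $w\in\{1,\ldots,q\}^j$ of length $|w|=j$, where $1\le j\le j^*$ and $j^*=1+\max\{l:J_l\ne\emptyset\}$. For $j<j^*$, its children are its $q$ extensions by one letter.

\medskip
\noindent\textit{Step 1: allocation of the summands.}
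Independently give each $i\in J_l$ at most one label. It receives label $B$ with probability $s_l^2$, each word $w$ with $|w|\le l$ with probability $s_{|w|}^2$, and each of the labels $\rI,\rII$ with probability $1/3$. This is possible because $\sum_{j\ge0}q^js_j^2\le2K^2\delta^2\le1/3$. Class $l$ has at most $5q^l$ available labels $\omega$, each with probability $\pi_{\omega,l}\ge s_l^2$.

Let $V_{\omega,l}$ be the sum of $v_iv_i\T$ over the $i\in J_l$ with label $\omega$, and let $V_\omega=\sum_lV_{\omega,l}$. We claim that some labelling satisfies, for all $l$ and all available $\omega$,
\begin{equation}\label{eq:labels}
\|\pi_{\omega,l}^{-1}V_{\omega,l}-\Sigma_l\|\le2^{-l-2},\qquad
\tr V_{\omega,l}\le2\pi_{\omega,l}M^{b(l+1)} .
\end{equation}
Apply Lemma~\ref{lem:sample} to $y_i=\pi_{\omega,l}^{-1/2}v_i\indc\{i\text{ has label }\omega\}$, $i\in J_l$, and in dimension one to $M^{-b(l+1)/2}|y_i|$. Both have size at most $r_l/s_l$. By \eqref{eq:scales}, the probability that \eqref{eq:labels} fails somewhere is at most
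\[
C\sum_{l\ge0}q^lM^{bl}\exp\{-K^2(2q)^{4l}4^{-l-2}/3\},
\]
which is below one for large $K$. Fix a labelling satisfying \eqref{eq:labels}. Write $B$ also for the set of indices with label $B$, and $S_\omega$ for the sum of $\eps_iv_i$ over the indices with label $\omega$.

We record three consequences. First, $\|V_{B,l}\|\le2s_l^2$ and $\|V_{B,l}\|_F^2\le\|V_{B,l}\|\tr V_{B,l}$. Since $2\beta>b/2$,
\begin{equation}\label{eq:VB}
\|V_B\|_F\le2\sum_ls_l^2M^{b(l+1)/2}\le CK^2\delta^2 .
\end{equation}
Second, $\sum_l2^{-l-2}=1/2$ gives $V_{\rI},V_{\rII}\succeq I_d/6$. Third, for the same reason, each word $w$ of length $j$ satisfies
\begin{equation}\label{eq:Tw}
\|V_w\|\le2s_j^2,\qquad T_w:=\sum_{l<j}s_l^{-2}V_{B,l}+s_j^{-2}V_w\succeq I_d/2 .
\end{equation}

\medskip
\noindent\textit{Step 2: the modified sums.}
For $i\in B$ and all words $w$, take independent $u_{i,w}$ with density $\cos^2(\pi x/2)$ on $[-1,1]$. This density vanishes at the endpoints, and its score has mean zero and variance $\pi^2$. Put
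\[
u_i=\sum_w(2q)^{-|w|}u_{i,w}.
\]
Then $u_i$ is symmetric, $|u_i|\le1$, and $a=\E|u_i|\ge(2q)^{-1}\E|u_{i,w}|\ge c$ by Jensen's inequality. For $\lambda\in\{1,1/a\}$, set
\[
S^{(\lambda)}=\lambda\sum_{i\in B}u_iv_i+\sum_{i\notin B}\eps_iv_i .
\]
Lemma~\ref{lem:block} and \eqref{eq:VB} give
\begin{equation}\label{eq:sandwich}
\Delta\Bigl(\sum_i\eps_iv_i\Bigr)\le3\max_\lambda\Delta(S^{(\lambda)})+CK\delta .
\end{equation}
Fix $\lambda$. Starting from the longest words, define
\[
Y_w=\lambda(2q)^{-|w|}\sum_{i\in B}u_{i,w}v_i+S_w+\sum_{w'\text{ child of }w}Y_{w'} .
\]
The terms on the right are independent, and so are the $Y_w$ of any fixed length. We have $S^{(\lambda)}=S_{\rI}+S_{\rII}+U$, where $U$ is the sum of the $q$ vectors $Y_w$ with $|w|=1$ and the unlabelled summands.

\medskip
\noindent\textit{Step 3: propagation of smoothness.}
We prove by downward induction on $j=|w|$ that, for large $K$,
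\begin{equation}\label{eq:induction}
\rho(Y_w)\le\rho_j:=10(2q)^j/s_j .
\end{equation}
Fix $\psi\in\mathcal C$ and a unit vector $e$, and put $x=T_w^{-1}e$. By \eqref{eq:Tw}, $|x|\le2$ and $x\T T_wx\le2$. Decompose
\[
e=e'+s_j^{-2}V_wx,\qquad e'=\sum_{l<j}\ \sum_{i\in B\cap J_l}c_iv_i,\qquad c_i=s_l^{-2}v_i\T x .
\]
Since $s_l\ge s_j$ for $l<j$, we have $\sum_ic_i^2\le s_j^{-2}x\T T_wx\le2s_j^{-2}$. Integrate by parts in the variables $u_{i,w}$. Their scores are independent and centered, and $\lambda\ge1$, so
\begin{equation}\label{eq:long}
|\E\partial_{e'}\psi(Y_w)|\le\pi(2q)^j\Bigl(\sum_ic_i^2\Bigr)^{1/2}\le\rho_j/2 .
\end{equation}
If $j=j^*$, then $V_w=0$, and \eqref{eq:induction} follows.

Let $j<j^*$ and put $f(y)=\E\psi(y+Y_w-S_w)$. The induction hypothesis for the $q$ children and Lemma~\ref{lem:smooth} give $\|\nabla^kf\|_F\le(2\rho_{j+1})^k$ for $k\le q$. Apply Lemma~\ref{lem:cumulant} to $S_w$ and $F(y)=f(y)x$. The term with $k=2$ is $\E\partial_{V_wx}\psi(Y_w)$. We bound the other terms, with sums over $i$ restricted to label $w$, so that $|v_i|\le r_j$. First,
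\[
|\E(x\T S_w)f(S_w)|\le(x\T V_wx)^{1/2}\le\sqrt2\,s_j .
\]
For $3\le k<q$, the contraction of $\kappa_k(S_w)$ with $x$ is $\kappa_k(\eps_1)\sum_i(v_i\T x)v_i^{\otimes(k-1)}$. By \eqref{eq:bessel} and \eqref{eq:Tw}, its norm is at most
\[
C\|V_w\|^{1/2}r_j^{k-2}(x\T V_wx)^{1/2}\le Cs_j^2r_j^{k-2}.
\]
For the remainder, \eqref{eq:labels} and $q-2>b$ give
\[
\sum_i|v_i|^q\le2s_j^2\sum_{l\ge j}r_l^{q-2}M^{b(l+1)}\le Cs_j^2r_j^{q-2}M^{bj}.
\]
With $h_j=r_j\rho_{j+1}$, it follows that
\[
s_j^{-2}|\E\partial_{V_wx}\psi(Y_w)|\le\frac{\sqrt2}{s_j}+C\rho_{j+1}\Bigl(\sum_{k=3}^{q-1}h_j^{k-2}+h_j^{q-2}M^{bj}\Bigr).
\]
Now $\rho_{j+1}=2qM^\beta\rho_j$, so \eqref{eq:scales} gives $h_j\le CK^{-1}(2q)^{-j}$. Since $(2q)^{q-2}\ge M^b$, the right side is at most $\rho_j/4+C\rho_j/K$, with $C$ independent of $j$. For large $K$ it is at most $\rho_j/2$. Together with \eqref{eq:long}, this proves \eqref{eq:induction}.

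The case $j=1$ and Lemma~\ref{lem:smooth} show that $U$ is $(q,C/(K\delta))$-smooth.

\medskip
\noindent\textit{Step 4: Gaussian replacement.}
Every partial sum of the independent summands $\eps_iv_i$ and $\lambda u_iv_i$ of $S^{(\lambda)}$ has covariance at most $CI_d$ and zero third cumulant. By \eqref{eq:class}, it has $L_m\le C\delta^{m-2}$ for $6\le m\le2q$. Lemma~\ref{lem:cumulant} then bounds its $k$th cumulant by $C\delta^{k-2}$ for $4\le k<q$.

Let $Z_{\rI}$ and $Z_{\rII}$ be centered Gaussian vectors with covariances $V_{\rI}$ and $V_{\rII}$, independent of each other and of everything else. By Step~3 and Lemma~\ref{lem:smooth}, $U+\sqrt t\,Z_{\rI}$ is $(q,C\min\{(K\delta)^{-1},t^{-1/2}\})$-smooth. For $k\ge4$, the $k$th power of this parameter has integral at most $C(K\delta)^{2-k}$. Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:tv1}
\dtv(S_{\rI}+U,Z_{\rI}+U)\le CK^{-2}.
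\end{equation}
Next apply that lemma with $W=Z_{\rII}$ and with $W=Z_{\rI}$, both of which are $(q,C)$-smooth. We obtain
\begin{equation}\label{eq:tv2}
\dtv(S_{\rI}+Z_{\rII},Z_{\rI}+Z_{\rII})\le C\delta^2,\qquad
\dtv(Z_{\rI}+S_{\rII}+U,Z)\le CK^2\delta^2 .
\end{equation}
The second bound also uses Lemma~\ref{lem:tilt}, \eqref{eq:VB} and $\Cov S^{(\lambda)}=I_d+(\lambda^2\E u_i^2-1)V_B$.

Let $\nu$ be the law of $S_{\rI}+U$ minus that of $Z_{\rI}+U$. For convex $A$,
\[
\Prob(S^{(\lambda)}\in A)-\Prob(Z_{\rI}+S_{\rII}+U\in A)=\int\Prob(S_{\rII}\in A-y)\,\nu(dy).
\]
By \eqref{eq:tv1}, replacing $S_{\rII}$ by $Z_{\rII}$ changes the integral by at most $CK^{-2}\dc(S_{\rII},Z_{\rII})$. By \eqref{eq:tv2}, the new integral has absolute value at most $C\delta^2$. The vectors $V_{\rII}^{-1/2}v_i$ with label $\rII$ satisfy \eqref{eq:class} with $15\delta$ in place of $\delta$, because $6^{p/(2p-4)}\le15$. Hence
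\[
\Delta(S^{(\lambda)})\le CK^2\delta^2+CK^{-2}\Delta^*(15\delta).
\]

\medskip
\noindent\textit{Step 5: the recursion.}
Insert this bound in \eqref{eq:sandwich} and fix $K$ sufficiently large. For some $C'$ depending only on $p$,
\[
\Delta^*(\delta)\le C'\delta+\Delta^*(15\delta)/30
\]
whenever $K\delta\le c$. Since $\Delta^*\le1$, the inequality holds for every $\delta>0$ after increasing $C'$. Iterating $m$ times gives $\Delta^*(\delta)\le2C'\delta+30^{-m}$. Let $m\to\infty$.
\end{proof}

\secti\iffalse\fi on{Proofs of the main results}\label{app:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\delta=L_p^{1/(p-2)}$. We may assume that $\delta$ is small, so that $L_p\le\delta$. Constants depend only on $p$.

\medskip
\noindent\textit{Step 1: truncation.}
Let $\mu_i=\E X_i\indc\{|X_i|\le1\}$ and $\bar X_i=X_i\indc\{|X_i|\le1\}-\mu_i$. Then $S=\sum_i(\bar X_i+\mu_i)$ outside an event of probability $L_p$. Also, $|\mu_i|\le\min\{1,\E|X_i|^p\}$. The second and third moment tensors of $\bar X_i$ differ from those of $X_i$ by at most $C\E|X_i|^p$ in Frobenius norm. By Lemma~\ref{lem:tilt}, the normal law with the mean and covariance of $\sum_i(\bar X_i+\mu_i)$ is within $C\delta$ of that of $Z$ in total variation. Standardizing the $\bar X_i$ increases $\delta$ and $\|\kappa_3(S)\|_F+\delta$ by at most constant factors. We may therefore assume that $|X_i|\le3$. Then $L_k\le C\delta^{p-2}$ for $p\le k\le8$.

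\medskip
\noindent\textit{Step 2: extraction and replacement of signs.}
Take independent copies $X_i'$ and put
\[
w_i=(X_i-X_i')/2,\qquad v_i=w_i\indc\{|w_i|\le8\delta\},\qquad y_i=X_i-v_i .
\]
Exchanging $X_i$ and $X_i'$ on $\{|w_i|\le8\delta\}$ preserves their joint law and $y_i$, and reverses $v_i$. Thus $X_i$ has the law of $y_i+\eps_iv_i$. Define
\[
\widetilde X_i=y_i+g_iv_i,\qquad \widetilde S=\sum_i\widetilde X_i .
\]
The moments of $\widetilde X_i$ and $X_i$ agree up to order three, and $\E|\widetilde X_i|^k\le C_k\E|X_i|^k$.

We have $\sum_i\E w_iw_i\T=I_d/2$ and $\sum_i\E|w_i|^p\le\delta^{p-2}$. Hence $\sum_i\E|w_i|^2\indc\{|w_i|>8\delta\}\le1/8$, and $\sum_i\E v_iv_i\T\succeq3I_d/8$. Assign independent uniform labels $\omega_i\in\{1,2\}$, and put
\[
\widehat V_m=\sum_{i:\omega_i=m}v_iv_i\T,\qquad
\mathcal G=\{\widehat V_1\succeq I_d/8,\ \widehat V_2\succeq I_d/8\}.
\]
Then $\E\widehat V_m\succeq3I_d/16$. For $l\ge0$, apply Lemma~\ref{lem:sample} with $\eta=2^{-l/2}/64$ to the vectors
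\[
v_i\indc\{\omega_i=m,\ 2^{2-l}\delta<|v_i|\le2^{3-l}\delta\}.
\]
Their expected squared lengths sum to at most $16^l$, and the values of $\eta$ sum to less than $1/16$. Consequently,
\begin{equation}\label{eq:good}
\Prob(\mathcal G^c)\le C\sum_{l\ge0}16^l\exp(-c2^l/\delta^2)\le C\delta .
\end{equation}
Condition on the pairs $(X_i,X_i')$ and the labels. On $\mathcal G$, we have $\sum_iv_iv_i\T\succeq I_d/4$. After standardization, Proposition~\ref{prop:signs} bounds the conditional distance $\dc(\sum_i\eps_iv_i,\sum_ig_iv_i)$ by $C\{\delta+(\sum_i|v_i|^p)^{1/(p-2)}\}$. Take expectations. Jensen's inequality, with $1/(p-2)\le1$, and \eqref{eq:good} give
\begin{equation}\label{eq:desmooth}
\dc(S,\widetilde S)\le C\delta .
\end{equation}

\medskip
\noindent\textit{Step 3: the smooth comparison.}
Now condition only on $\omega=(\omega_i)$. Then $\widetilde S=\widetilde S_1+\widetilde S_2$, where the sums over the two labels are independent. Let $Z_1,Z_2$ be independent centered Gaussian vectors with the same covariances, so that $Z_1+Z_2$ is standard normal. Put $\alpha(\omega)=\Prob(\mathcal G^c\mid\omega)$.

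Given the pairs, $\widetilde S_1$ is Gaussian with covariance $\widehat V_1$. Let $W$ be the sum of two independent vectors. The first is $N(0,I_d/8)$. The second, given the pairs, is Gaussian with the conditional mean of $\widetilde S_1$ and covariance $(\widehat V_1-I_d/8)\indc_{\mathcal G}$. Then $\dtv(\widetilde S_1,W)\le\alpha(\omega)$, and $W$ is $(6,C)$-smooth. If $\alpha(\omega)\le1/2$, then $\Cov Z_2\succeq\E(\widehat V_2\mid\omega)\succeq I_d/16$, so $Z_2$ is also $(6,C)$-smooth. Use Lemma~\ref{lem:compare} to replace $\widetilde S_2$ by $Z_2$, and then $\widetilde S_1$ by $Z_1$. This yields
\begin{equation}\label{eq:final}
\dtv(\widetilde S,Z)\le2\alpha(\omega)+C\sum_{m=1}^2\sum_{k=3}^5\|\kappa_k(\widetilde S_m)\|_F+CL_6 .
\end{equation}
The inequality is trivial if $\alpha(\omega)>1/2$.

We have $L_6\le C\delta$. For $k=4,5$, Lemma~\ref{lem:cumulant} bounds the cumulants by $CL_k\le C\delta$ if $p\le4$, and by $CL_{2k-2}^{1/2}\le C\delta$ if $p\ge4$. Finally, $\kappa_3(\widetilde S_m)=\sum_{i:\omega_i=m}\E X_i^{\otimes3}$. Its mean over the labels is $\kappa_3(S)/2$, and its mean squared deviation is
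\[
\frac14\sum_i\|\E X_i^{\otimes3}\|_F^2\le\sum_i(\E|X_i|^p)^{6/p}\le L_p^{6/p}=\delta^{6(p-2)/p}\le\delta^2 .
\]
The left side of \eqref{eq:final} does not depend on the labels. Average over them, and use \eqref{eq:good} and \eqref{eq:desmooth}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:lyap} and~\ref{cor:iid}]
The triangle inequality gives $\|\kappa_3(S)\|_F\le L_3$. Inequality \eqref{eq:bessel} with $P_i=X_i^{\otimes2}$ gives $\|\kappa_3(S)\|_F\le L_4^{1/2}$. Theorem~\ref{thm:main} with $p=3,4$ proves Corollary~\ref{cor:lyap}, which implies Corollary~\ref{cor:iid}(i). In part (ii), $\gamma\ge1$, and for $4\le p<6$,
\[
L_p^{1/(p-2)}\le\gamma^2d^{p/(2p-4)}/\sqrt n .
\]
Choose $p$ close enough to six.
\end{proof}

\section{Proof of the lower bounds}\label{app:lower}
\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Put $h=\sqrt{d/n}\le1$. Both claims are trivial for bounded $d$, so assume that $d$ is large.

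(i) Let $m(t)=\E e^{t\eta}-1$. All moments of $\eta$ are nonnegative, with $\E\eta=0$, $\E\eta^2=1$ and $\E\eta^3=3/2$. Hence $t^2/2+t^3/4\le m(t)\le Ct^2$ on $[0,2]$. For distinct coordinates $S_j,S_k$ of $S$,
\[
\E e^{tS_j}=\{1+m(th)/d\}^n,\qquad
\E e^{S_j+S_k}=\{1+2m(h)/d\}^n\le(\E e^{S_j})^2 .
\]
It follows that $\E e^{2S_j}\le C$ and $\log\E e^{S_j}\ge1/2+h/4-C/n\ge1/2+h/8$, since $hn\ge d$. For the convex function $H(x)=\sum_je^{x_j}$, we therefore have $\E H(S)-\E H(Z)\ge dh/8$, and both variances are at most $Cd$. Apply Chebyshev's inequality to the convex set $\{H\le\E H(Z)+dh/16\}$. This gives $\Delta(S)\ge1-C/(dh^2)=1-Cn/d^2$.

(ii) Here $S\in h\mathbb Z^d$ and $|S|^2=d+n^{-1}\sum_{i\ne j}\xi_i\T\xi_j$, so $|S|^2$ has mean $d$ and variance at most $2d$. For $t>0$, let $A$ be the convex hull of the points $x\in h\mathbb Z^d$ with $|x|^2\le d+t$. Then $\Prob(S\notin A)\le2d/t^2$. If $y=\sum_k\lambda_kx_k$ is a convex combination of these points, then
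\[
|y|^2+\operatorname{dist}(y,h\mathbb Z^d)^2\le|y|^2+\sum_k\lambda_k|x_k-y|^2=\sum_k\lambda_k|x_k|^2\le d+t .
\]
At $y=Z$, the left side is a sum of $d$ independent variables. Its variance is at most $Cd$, and its mean is at least $d+c_0h^2d$ for an absolute $c_0>0$. Taking $t=c_0h^2d/2$ gives $\Prob(Z\in A)\le Cd/t^2$. Hence $\Delta(S)\ge1-C/(h^4d)=1-Cn^2/d^3$.
\end{proof}

\end{document}
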